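\documentclass[10pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\newtheorem{intcoro}[intthm]{Corollary}

\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Ql}{{\mathbb{Q}_\ell}}
\newcommand{\Qb}{{\overline{\mathbb{Q}}}}
\newcommand{\AAA}{\mathscr{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fH}{\mathfrak{H}}
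\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ord}{\mathrm{ord}}

\title{A local to global principle\\ for cycles on abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an abelian variety over a sufficiently large number field. We prove that an $\ell$-adic Tate class on $A$ is a Hodge class as soon as its specialization at a single place is the class of an algebraic cycle with rational coefficients. The place, taken prime to $2\ell$, may be any ordinary place or any place in a certain set of density one. This gives a local to global principle for cycles of every codimension on abelian schemes, and it shows that the Mumford--Tate conjecture is equivalent to a rationality statement on one reduction. The proof combines auxiliary polynomials in the $\ell$-adic Siegel tower with the dynamics of Hecke orbits.
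\end{abstract}

\section{Introduction}

Let $\ell$ be a prime, let $S$ be a normal connected scheme, flat and of finite type over $\Zz[1/2\ell]$, and let $\pi:\AAA\to S$ be an abelian scheme. Gajda and Petersen \cite{GP} studied how far homomorphisms of abelian schemes are determined by their fibres. Their criteria rest on the Tate conjecture for homomorphisms. That theorem implies that a homomorphism between closed fibres has a multiple which extends over $S$, provided it commutes with the $\ell$-adic monodromy. For cycles of higher codimension the Tate conjecture is open, and it is not even known that Tate classes are $\Ql$-linear combinations of Hodge classes. The latter assertion is the Mumford--Tate conjecture.

We show that a local to global principle holds nevertheless, in every codimension. Call an $\ell$-adic class \emph{algebraic} if it is a $\Qq$-linear combination of cycle classes. We use a convexity condition CC on the Newton slopes of an abelian variety over $\ol{\Ff}_p$ (Definition \ref{CC}). Every ordinary abelian variety satisfies it. So do the reductions of any abelian variety over a sufficiently large number field, at a set of places of density one.

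\begin{intthm}[Thm. \ref{schemes}]\label{thmA}
Let $t\in H^0(S,R^{2i}\pi_*\Ql(i))$. The following are equivalent:
\begin{enumerate}
\item[(a)] For every $s\in S(\Cc)$ the class $t_s$ is a rational Hodge class.
\item[(b)] For every closed point $s$ of $S$ the class $t_{\ol s}$ is algebraic.
\item[(c)] For one closed point $s$ of $S$ whose geometric fibre satisfies CC, the class $t_{\ol s}$ is algebraic.
\end{enumerate}
\end{intthm}

The new implication is (c)$\Rightarrow$(a). It is a version of Deligne's Principle B \cite{Del82} which passes from characteristic $p$ to characteristic zero. The implication (a)$\Rightarrow$(b) was recently proved in \cite{OAI2}, using the Hodge conjecture for CM abelian varieties \cite{OAI1}; see \cite{Mil26}. We also use that result in the proof of (c)$\Rightarrow$(a), to compare rational structures. Over a number field we obtain:

\begin{intcoro}[Thm. \ref{cycles}, Cor. \ref{MTcrit}]\label{corB}
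Let $A/\Qb$ be an abelian variety and let $w\nmid 2\ell$ be a place of good reduction such that $A_w$ satisfies CC.
\begin{enumerate}
\item[(a)] The Hodge classes on $A$ are exactly the $\ell$-adic Tate classes on $A$ whose specialization to $A_w$ is algebraic.
\item[(b)] The Mumford--Tate conjecture holds for $A$ and $\ell$ if and only if, for every $n$, the space of Tate classes on $A^n$ is spanned by classes which are algebraic on $A_w^n$.
\end{enumerate}
\end{intcoro}

Both statements are deduced from a comparison theorem which does not depend on \cite{OAI1,OAI2}. For $A/\Qb$ let $V(A)$ be its first rational homology group, $\MT(A)$ its Mumford--Tate group and $G_\ell(A)$ its connected $\ell$-adic monodromy group. A \emph{$w$-congruence} from $A$ to $B$ is a quasi-isogeny $A_w\to B_w$ which is compatible, up to a scalar, with some polarizations of $A$ and $B$. It identifies $V(A)\otimes\Ql$ with $V(B)\otimes\Ql$, but in general it does not identify $V(A)$ with $V(B)$.

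\begin{intthm}[Thm. \ref{main}]\label{thmC}
Let $A$ and $B$ be abelian varieties over $\Qb$ with good reduction at a place $w\nmid2\ell$, and fix a $w$-congruence. Let $H$ be an algebraic $\Qq$-subgroup of $\GL_{V(B)}$ containing $\MT(B)$. If $G_\ell(A)\subset H_\Ql$, then $\MT(A)_\Ql\subset H_\Ql$.
\end{intthm}

\begin{intcoro}[Cor. \ref{transfer}]
A $w$-congruence, with $w\nmid 2\ell$, which identifies $G_\ell(A)$ with $G_\ell(B)$ also identifies $\MT(A)_\Ql$ with $\MT(B)_\Ql$. In that case the Mumford--Tate conjecture at $\ell$ holds for $A$ if and only if it holds for $B$.
\end{intcoro}

To prove Theorem \ref{thmC} we consider the abelian varieties obtained from $A$ by $\ell$-power isogenies coming from $H(\Ql)$. Their number is exponential in their height, and modulo $w$ they are all linked to the Shimura variety of $H$. The product formula then forces their complex moduli points into polynomially many small regions of the $\ell$-adic Siegel tower. This is possible only if the derived group of $H$ is rational with respect to $V(A)$. A second auxiliary polynomial shows that this group is normalized by $\MT(A)$.

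We rely on the theorem of Richard and Yafaev \cite{RY} on Galois orbits in Hecke orbits and on Viehmann's description \cite{Vie} of the components of Rapoport--Zink spaces. The use of one finite place to produce auxiliary polynomials is familiar from Heath-Brown's determinant method \cite{HB}. The proof of Proposition \ref{rational} is modelled on the closing lemma of Einsiedler, Margulis and Venkatesh \cite{EMV}. Earlier work on moving cycles between characteristics includes Andr\'e's specialization of motivated cycles \cite{And06}, Milne's rational Tate classes \cite{Mil09}, and the formal lifting theorem of Bloch, Esnault and Kerz \cite{BEK}, whose hypothesis concerns the Hodge filtration and not the Galois action.

We do not prove the Mumford--Tate conjecture itself. By \cite[Thm. 3.1]{Mil26}, every Tate class on $A$ specializes to a $\Ql$-linear combination of algebraic classes. Our method needs a $\Qq$-linear combination, and Corollary \ref{corB} shows that this is the only remaining difference.

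\medskip\noindent
{\bf Structure of the paper.} Section 2 recalls facts on monodromy groups and proves two lemmas on semisimple groups. Section 3 constructs auxiliary polynomials from torsion points of the universal abelian scheme. Theorem \ref{thmC} is proved in Section 4. In Section 5 we construct CM lifts and deduce Theorem \ref{thmA} and Corollary \ref{corB}.

\section{Preliminaries}

\subsection*{Notation}
We view $\Qb$ inside $\Cc$. For a number field $K$ we give $\Gal(K)=\Gal(\Qb/K)$ its Haar probability measure. The symbol $\|\cdot\|$ denotes the $\ell$-adic maximum norm of a vector or matrix. A subscript $\ell$ on a $\Qq$-vector space means $\otimes\,\Ql$. The identity component of a real Lie group is marked by $^+$. Symplectic similitude groups act on $\Qq(1)$ through the multiplier. The letters $C$ and $c$ denote large and small positive constants which may change from line to line. They depend on the fixed data, but never on the parameters $j,k,T$ or on a varying point or polynomial.

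\subsection*{Monodromy groups}
For $A/\Qb$, the group $G_\ell(A)$ is the identity component of the Zariski closure of the Galois image on $V_\ell(A)=V(A)_\ell$, for any model of $A$ over a number field. The Mumford--Tate conjecture asserts that $G_\ell(A)=\MT(A)_\Ql$.

\begin{thm}\label{known}
Let $A/\Qb$ be an abelian variety.
\begin{enumerate}
\item[(a)] (Deligne \cite{Del82}) $G_\ell(A)\subset\MT(A)_\Ql$.
\item[(b)] (Faltings \cite{Fal}) $G_\ell(A)$ is reductive, with commutant $\End^0(A)_\ell$.
\item[(c)] (\cite[Thm. 1.3.1]{Vas}, \cite[Cor. 2.11]{UY}) $G_\ell(A)$ and $\MT(A)_\Ql$ have the same connected centre.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{Del71}, \cite{And92}, {\cite[\S3]{Moo}}]\label{fixed}
Consider a principally polarized abelian scheme over a smooth connected complex variety $Y$. Let $\tau$ be the period of one fibre, $h_\tau$ its Hodge structure, and $P$ the identity component of the Zariski closure of the monodromy group. Then $P$ is semisimple and is normalized by $h_\tau$. The period map of the universal cover of $Y$ takes values in $P(\Rr)^+\tau$.
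\end{thm}

\subsection*{Two lemmas on semisimple groups}
The first lemma is a form of the contraction inequality of Eskin and Margulis \cite{EM}.

\begin{lemm}\label{expand}
Let $H$ be a connected reductive $\Ql$-group such that all simple factors of $N=H^{\rm der}$ are isotropic. Let $U_H\subset H(\Ql)$ be a compact open subgroup. Let $E'$ be a representation of $H$, trivial on the centre and without non-zero invariants, with a $U_H$-invariant norm. There is a symmetric, compactly supported, $U_H$-bi-invariant probability measure $\mu$ on $N(\Ql)U_H$ such that
$$\mu^{*j}\{g:\|gt\|\le\|t\|\}\le Ce^{-cj}\qquad\text{for all } j\ge1 \text{ and } 0\ne t\in E'.$$
\end{lemm}

\begin{proof}
Decompose $E'$ into irreducible representations $E_i$. Choose a cocharacter $\chi$ of $N$ which is non-trivial in every simple factor, and put $a=\chi(\ell)$. On each $E_i$ it acts non-trivially with determinant one, so it has weights of both signs. Let ${\rm pr}$ be the projection of $E_i$ onto the eigenspaces expanded by $a$.

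For $0\ne t\in E_i$, the regular function $u\mapsto{\rm pr}(ut)$ on $H$ is non-zero by irreducibility. Its zeros in $U_H$ therefore have measure zero. By compactness of the projective space of $E_i$, for each $\epsilon>0$ there is $\epsilon'>0$, independent of $t$, such that $\|{\rm pr}(ut)\|\ge\epsilon'\|t\|$ outside a set of measure $\epsilon$. Thus $\log(\|a^mut\|/\|t\|)$ is at least $m\log\ell+\log\epsilon'-C$ outside that set, and at least $-Cm$ everywhere. Taking $\epsilon$ small and then $m$ large, its mean over $U_H$ is at least $1$. The same holds for $a^{-1}$.

Let $\mu$ be the law of $u'a^{\pm m}u$, with $u,u'\in U_H$ and the sign chosen uniformly and independently. Since $\log(\|gt\|/\|t\|)$ is bounded on the support of $\mu$, Taylor's formula gives, for a small $s>0$,
$$\int\|gt\|^{-s}d\mu(g)\le e^{-c}\|t\|^{-s}\qquad(0\ne t\in E_i).$$
Iterate this $j$ times and apply Markov's inequality to the largest component of a given vector of $E'$.
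\end{proof}

The second lemma uses the commutator argument of Solovay and Kitaev, cf. \cite{DN}.

\begin{lemm}\label{schwarz}
Let $N\subset\GL_m$ be a connected semisimple $\Qq$-group of dimension $r$ whose $\Ql$-simple factors are isotropic. Let $\Lambda$ be the intersection of $N(\Rr)^+$ with a congruence subgroup of $N(\Zz[1/\ell])$.
\begin{enumerate}
\item[(a)] $\Lambda$ is dense in $N(\Rr)^+$.
\item[(b)] Identify $I=[-1,1]^r$ with a subset of $N(\Rr)^+$ by a real analytic chart, and let $\mathbb D\subset\Cc^r$ be the closed polydisc of radius $4$. There is $\alpha>0$ with the following property for all large $j$. If $\phi$ is holomorphic on $\mathbb D$ and vanishes at all $\lambda\in\Lambda\cap I$ with $\|\lambda\|\le\ell^j$, then
$$\sup_I|\phi|\le\exp(-e^{j^\alpha})\sup_{\mathbb D}|\phi|.$$
\end{enumerate}
\end{lemm}

\begin{proof}
Part (a) is strong approximation away from $\ell$ for the simply connected cover of $N$ \cite[Thm. 7.12]{PR}.

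Put $\Lambda_j=\{\lambda\in\Lambda:\|\lambda\|\le\ell^j\}$, and fix a compact neighbourhood $\Omega$ of $I\cup\{1\}$ in $N(\Rr)^+$. Suppose that every point of $\Omega$ is within $\epsilon$ of $\Lambda_j$, where $\epsilon$ is small. As $\Lie N$ is perfect, an element within $O(\epsilon)$ of $1$ is, up to $O(\epsilon^{3/2})$, a product of a bounded number of commutators of elements within $O(\epsilon^{1/2})$ of $1$. Replacing these elements by $\epsilon$-approximations from $\Lambda_j$ changes the product by $O(\epsilon^{3/2})$. Applying this to the error of a first approximation, we find that every point of $\Omega$ is within $\epsilon^{4/3}$ of $\Lambda_{Cj}$. Starting from (a) and iterating, we see that $\Lambda_j\cap I$ is $\epsilon_j$-dense in $I$ for large $j$, where $\epsilon_j=e^{-j^{\alpha'}}$ and $\alpha'>0$.

Assume $\sup_{\mathbb D}|\phi|=1$. The Taylor polynomial $\phi_q$ of degree $q$ differs from $\phi$ by at most $C2^{-q}$ on $I$. Markov's inequality for derivatives of polynomials gives
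$$\sup_I|\phi_q|\le C2^{-q}+C\epsilon_jq^2\sup_I|\phi_q|.$$
Take $q=\lfloor c\,\epsilon_j^{-1/2}\rfloor$ and any $\alpha<\alpha'$.
\end{proof}

\section{The universal abelian scheme}

{\em In this section $A$ is a principally polarized abelian variety of dimension $d\ge2$ over a number field $K$. We fix an integer $n\ge3$ prime to $\ell$, and we assume that $A[n]$ is $K$-rational.}

Let $X/\Zz[1/n\ell]$ be the moduli scheme of principally polarized abelian schemes of dimension $d$ with level $n$ structure, level structures being symplectic similitudes. Let $X_k\to X$ be the finite \'etale cover which adds a level $\ell^k$ structure, and let $X_\infty=\varprojlim X_k$. Put
$$G=\{g\in\GSp_{2d}(\Ql):\text{the multiplier of $g$ is a unit}\},\qquad U=\GSp_{2d}(\Zz_\ell),$$
and let $U(k)\subset U$ be the kernel of reduction modulo $\ell^k$. Note that $\|g^{-1}\|=\|g\|$ for $g\in G$. The group $G$ acts on the right on $X_\infty$ by $\ell$-power quasi-isogenies. This action preserves the Hodge line bundle $\omega$, which is ample on $X$ \cite{FC}.

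A symplectic basis of $H_1(A(\Cc),\Zz)$ identifies $V:=V(A)$ with $\Qq^{2d}$. It also determines a period $\tau_0$ in the Siegel space $\fH$, a point $x\in X_\infty(\Qb)$ and a representation $\rho_A:\Gal(K)\to U$, with
\begin{equation}\label{galois}
\sigma(xg)=x\rho_A(\sigma)g\qquad(\sigma\in\Gal(K),\ g\in G).
\end{equation}
Let $\Gamma\subset\Sp_{2d}(\Zz[1/\ell])$ be the principal congruence subgroup of level $n$. The part of $X_\infty(\Cc)$ above the component of $X(\Cc)$ containing $A$ is $\Gamma\backslash(\fH\times G)$. We write its points as $[\tau,g]$, so that $xg=[\tau_0,g]$. Images in $X_k$ are denoted by the same symbols.

\begin{thm}[Richard--Yafaev]\label{tight}
There are a compact set $\Omega\subset\fH$ and $\eta>0$ such that, for every $g\in G$, the set of $\sigma\in\Gal(K)$ with $\sigma(xg)\in[\Omega,U]$ has measure at least $\eta$.
\end{thm}

\begin{proof}
By Faltings' finiteness theorem, the $\ell$-Hecke orbit of $A$ in $X$ has finitely many points over each number field. Under this hypothesis \cite[Thm. 1.15]{RY} states that every sequence in the orbit has a subsequence for which the uniform measures on the Galois orbits, over some finite extension of $K$, converge tightly to a probability measure. If the assertion failed, there would be a sequence whose Galois orbits over $K$ lose all their mass at infinity. This property persists over finite extensions, which is a contradiction.
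\end{proof}

Let $\mathcal A\to X$ be the universal abelian scheme and let $\mathcal L$ be a symmetric, rigidified, relatively very ample line bundle on it. For some $c_0\ge1$, finitely many sections of $\mathcal L\otimes\omega^{c_0}$ define a morphism $\theta:\mathcal A\to\mathbb P^{n_0}$ over $\Zz[1/n\ell]$ which embeds every fibre. For $1\le i\le k$ and $1\le b\le2d$, let $z_{ib}:X_k\to\mathcal A$ be the torsion point which corresponds to $\ell^{-i}e_b$ under the level structure.

\begin{defi}
A {\bf $k$-form} is a polynomial $Q$ in $2dk$ blocks of $n_0+1$ variables, homogeneous of degree $k^2$ in each block. We evaluate it on $X_k$ at the points $\theta(z_{ib})$. For $\Sigma\subset X_k(\Cc)$, let $r_k(\Sigma)$ be the codimension, in the space of complex $k$-forms, of the subspace of forms vanishing on $\Sigma$.
\end{defi}

There are at most $e^{Ck^3}$ monomials. Since $[\ell^k]^*\mathcal L\cong\mathcal L^{\ell^{2k}}$, each $z_{ib}^*\mathcal L$ has finite order. Hence a $k$-form with integer coefficients gives a section on $X_k$ of
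\begin{equation}\label{bundle}
\omega^\kappa\otimes\cE,\qquad\kappa=2dc_0k^3,\quad\cE\text{ a line bundle of finite order}.
\end{equation}
For an absolute value $v$ of $\Qb$ and $s\in X_k(\Qb)$, we write $|Q(s)|_v$ for the absolute value of $Q$ at coordinate vectors of $v$-adic maximum norm one.

\begin{lemm}\label{separate}
Every point of $\fH$ has a neighbourhood $\Omega'$ with the following property for all large $k$. If $\tau_1,\dots,\tau_m\in\Omega'$ and $u_1,\dots,u_m\in U$ are pairwise incongruent modulo $\ell^k$, then $r_k(\{[\tau_1,u_1],\dots,[\tau_m,u_m]\})=m$.
\end{lemm}

\begin{proof}
Over $\fH$ the family $\mathcal A$ is the real manifold $\fH\times(\Rr/\Zz)^{2d}$, and $z_{ib}[\tau,u]=(\tau,\ell^{-i}ue_b)$. Represent points of $\mathbb P^{n_0}(\Cc)$ by Hermitian unit vectors. As $\theta$ is injective on fibres, compactness gives $\Omega'$ and $\vartheta<1$ such that
$$|\langle\theta(\tau,z),\theta(\tau',z')\rangle|\le\vartheta$$
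whenever $\tau,\tau'\in\Omega'$ and $z-z'$ has order $\ell$. If $u\not\equiv u'$ modulo $\ell^k$, then $\ell^{-i}(u-u')e_b$ has order $\ell$ for some $i\le k$ and some $b$. So the Gram matrix of the $m$ unit vectors $\bigotimes_{i,b}\theta(z_{ib}[\tau_a,u_a])^{\otimes k^2}$ has off-diagonal entries of modulus at most $\vartheta^{k^2}$. Since $m\le\ell^{4d^2k}$, it is invertible for large $k$.
\end{proof}

\begin{lemm}\label{liouville}
Let $j,k\ge1$ and let $g\in G$ satisfy $\|g\|\le\ell^j$.
\begin{enumerate}
\item[(a)] Each point $\theta(z_{ib}(xg))$ has logarithmic Weil height at most $Cj$.
\item[(b)] Fix an absolute value $v$ of $\Qb$ and $\eta>0$. There is a constant $C_1$, independent of $j,k,g$, with the following property. Let $Q$ be a $k$-form with integer coefficients bounded by $e^L$, where $L\ge0$. If
$$|Q(\sigma(xg))|_v\le\exp(-C_1(L+jk^3))$$
for a set of $\sigma\in\Gal(K)$ of measure at least $\eta$, then $Q(xg)=0$.
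\end{enumerate}
\end{lemm}

\begin{proof}
The abelian variety at $xg$ is linked to $A$ by an isogeny of degree at most $\ell^{2dj}$, so its Faltings height is at most $Cj$. By the comparison of heights in \cite[\S3]{Fal}, the height $h_X$ of its moduli point in the Satake compactification is also at most $Cj$. The theorem of Silverman and Tate \cite[Thm. A]{Sil} bounds the difference between $h\circ\theta$ and the N\'eron--Tate height on a fibre by $C(h_X+1)$. The N\'eron--Tate height vanishes at torsion points, which proves (a).

Suppose $Q(xg)\ne0$. By the product formula and (a), the normalized sum of $\log|Q(xg)|$ over all places of a field of definition is at least $-Cjk^3$. The terms are at most $0$ at finite places and at most $L+Ck^3$ at infinite places. The places in the hypothesis have total weight at least $\eta/[K:\Qq]$. This is impossible if $C_1$ is large.
\end{proof}

\section{Congruences}

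{\em In this section $A$, $B$, $w$ and $H$ are as in Theorem \ref{thmC}, with $G_\ell(A)\subset H_\Ql$. We write $f:A_w\to B_w$ for the congruence, $\Ff$ for the residue field of $w$, and $p$ for its characteristic. We choose $n$ prime to $p\ell$.}

\begin{lemm}\label{normalize}
To prove Theorem \ref{thmC} we may assume the following.
\begin{enumerate}
\item[(a)] We have $d\ge2$, the group $H$ is connected, reductive and contained in $\GSp_{V(B)}$, and all $\Ql$-simple factors of $N=H^{\rm der}$ are isotropic.
\item[(b)] $A$ and $B$ are principally polarized, and $f$ is a $p$-power quasi-isogeny which preserves the polarizations.
\item[(c)] Let $y\in X_\infty(\Qb)$ be $B$ with the level structures transported from $x$ by $f$. The reductions $x_w$ and $y_w$ are joined by a chain of smooth projective connected $\Ff$-curves mapping to $X_\infty$.
\end{enumerate}
\end{lemm}

\begin{proof}
Replace $H$ by $(H\cap\GSp_{V(B)})^\circ$. Its real Lie algebra contains the scalars and is normalized by the complex structure of $B$. It is therefore stable under transposition for the positive definite Riemann form, so $H$ is reductive. Choose a totally real field $F\ne\Qq$ such that $H$ splits over all $\ell$-adic completions of $F$. Replace $A$ and $B$ by $A\otimes\cO_F$ and $B\otimes\cO_F$, polarized by means of the trace form. Replace $H$ by $(\Res_{F/\Qq}H_F\cap\GSp)^\circ$. The groups $\MT$ and $G_\ell$ act diagonally, so the hypothesis is preserved and the new conclusion implies the old one. This gives (a).

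Passing to isogenous varieties, we make both polarizations principal and make $f$ an isomorphism on all prime-to-$p$ Tate modules. Then $(B_w[p^\infty],f)$ is a point of the reduced Rapoport--Zink space $\mathcal M$ of the polarized $p$-divisible group $A_w[p^\infty]$. By \cite[Thm. 1 and \S2]{Vie}, the connected component of a point of $\mathcal M$ is determined by the valuation of the multiplier and by the Tate lattice of the \'etale part.

Let $V^0\subset V_p(B)$ be the rational Tate module of the connected part; it is coisotropic. The stabilizer of $V^0$ in $\GSp(V_p(B))$ contains elements with any prescribed multiplier and any prescribed action on $V_p(B)/V^0$. Moving the lattice $T_p(B)$ by such an element, we achieve (b) and put $(B_w[p^\infty],f)$ in the component of $(A_w[p^\infty],{\rm id})$.

The irreducible components of $\mathcal M$ are projective \cite[Prop. 2.32]{RZ}, so the two points are joined by a chain of smooth projective curves $Y\to\mathcal M$. Each $Y$ carries a principally polarized abelian scheme with a $p$-power quasi-isogeny from $A_w\times Y$. Transporting the level structures gives (c).
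\end{proof}

{\em From now on we make these assumptions and view $H_\Ql$ inside $\GSp_{2d}$.} Put
$$U_H=U\cap H(\Ql),\quad \cG=N(\Ql)U_H,\quad\cG(j)=\{g\in\cG:\|g\|\le\ell^j\},$$
and $\Delta_k=[U_H:U_H\cap U(k)]$. The group $\cG$ is open in $H(\Ql)$, hence unimodular, and $\cG(j)$ consists of at most $\ell^{Cj}$ cosets $gU_H$. Enlarge $K$ so that $A$ and $B$ are defined over $K$ with their level $n$ structures, have good reduction at $w$, and have Galois images inside $U_H$. By \eqref{galois} and its analogue for $y$, the sets $x\cG(j)$ and $y\cG$ are stable under $\Gal(K)$.

We first count the conditions imposed by the orbit of $y$.

\begin{lemm}\label{jets}
For $k,T\ge2$, the complex $k$-forms which vanish on $X_{k,\Cc}$ to order at least $T$ at every point of $y\cG$ form a subspace of codimension at most $\Delta_k(kT)^C$.
\end{lemm}

\begin{proof}
Let $\Sh_k$ be the complex Shimura variety of $H$ and the Hodge structure of $B$, with the level induced from $X_k$. It is smooth and maps to $X_{k,\Cc}$, and its image contains $y\cG$. The map $\Sh_k\to\Sh_0$ is finite \'etale of degree at most $\Delta_k$.

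Let $\kappa'\ge1$ and let $\cE$ be a line bundle on $X_{k,\Cc}$ of finite order $e$. We claim that the restrictions to $\Sh_k$ of the global sections $\phi$ of $\omega^{\kappa'}\otimes\cE$ span a space of dimension at most $C\Delta_k\kappa'^{\,\dim\Sh_0}$. Fix a point $z$ in each component $Y$ of $\Sh_0$. Let $Y'$ be a component of $\Sh_k$ of degree $\Delta'$ over $Y$. Suppose that $\phi|_{Y'}\ne0$ vanishes to order at least $m$ at all points above $z$. By Koecher's principle $\phi^e$ extends to the Satake compactification. The norm of $\phi^e|_{Y'}$ is therefore a non-zero section of $\omega^{e\kappa'\Delta'}$ on the Baily--Borel compactification of $Y$, a fixed projective variety. Its order at $z$ is at least $em\Delta'$, so $m\le C\kappa'$. Thus $\phi|_{\Sh_k}$ is determined by its jets of order $C\kappa'$ at $C\Delta_k$ points, which proves the claim.

Choose $c_1\ge1$ and finitely many pairs $(s_a,\partial_a)$ of sections of $\omega^{c_1}$ and $T_X\otimes\omega^{c_1}$ on $X_\Cc$ such that the $s_a\partial_a$ generate $T_X\otimes\omega^{2c_1}$. The bundle $\cE$ has a flat connection. In a local trivialization of $\omega$ and a flat one of $\cE$, the formula
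$$D_a\phi=s_a\,\partial_a\phi-(\kappa'/c_1)\,\phi\,\partial_as_a$$
defines a global operator $\omega^{\kappa'}\otimes\cE\to\omega^{\kappa'+2c_1}\otimes\cE$ on $X_{k,\Cc}$ with symbol $s_a\partial_a$. A section vanishes to order at least $T$ at a point if and only if its images under all $D_1^{m_1}D_2^{m_2}\cdots$ with $\sum m_a<T$ vanish there. There are at most $T^C$ such operators. By \eqref{bundle}, the claim applies to each of them with $\kappa'\le C(k^3+T)$.
\end{proof}

Let $\cO$ be the ring of integers of the completed maximal unramified extension of $K_w$. The points $x$ and $y$ extend to $\cO$-points of every $X_m$. For a section $\phi$ of a line bundle on the regular scheme $X_{m,\cO}$ and $z\in X_m(\Ff)$, let $\ord_z\phi$ be its order with respect to the maximal ideal at $z$.

\begin{lemm}\label{propagate}
Let $\kappa\ge1$ and let $\cE$ be a line bundle of finite order on $X_{m,\cO}$. Every section $\phi$ of $\omega^\kappa\otimes\cE$ satisfies
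$$\ord_{y_w}\phi\le C(\ord_{x_w}\phi+\kappa),$$
where $C$ is independent of $m$, $\kappa$, $\cE$ and $\phi$.
\end{lemm}

\begin{proof}
It suffices to compare the orders at two points $z,z'$ of one curve $Y$ from Lemma \ref{normalize}(c), assuming $\ord_z\phi$ finite. Lift $Y$ to a smooth projective curve $\tilde Y/\cO$. The graph of $Y\to X_m$ embeds $Y$ in the regular scheme $\tilde Y\times_\cO X_{m,\cO}$. Let $J$ be its ideal. The vector bundle $\mathcal N=J/J^2$ does not depend on $m$, because $X_m\to X$ is \'etale. Pulling $\phi$ back to the product does not change its orders.

Let $a\le\ord_z\phi$ be maximal such that $\phi$ vanishes modulo $J^a$. The leading term of $\phi$ is a non-zero section of ${\rm Sym}^a\mathcal N\otimes\omega^\kappa\otimes\cE$ on $Y$. A fixed full flag in $\mathcal N$ filters this bundle by line bundles of degree at most $C(a+\kappa)$. Hence the leading term vanishes at $z'$ to order at most $C(a+\kappa)$. On the other hand, let $J'$ be the maximal ideal at $z'$ and put $b=\ord_{z'}\phi\ge a$. Since $J$ is generated at $z'$ by part of a regular system of parameters, we have $J^a\cap J'^b=J^aJ'^{\,b-a}$. So the leading term vanishes at $z'$ to order at least $b-a$.
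\end{proof}

The two lemmas transfer the count from $y$ to $x$.

\begin{prop}\label{rank}
For $j,k\ge2$ we have $r_k(x\cG(j))\le\Delta_k(jk)^C$.
\end{prop}

\begin{proof}
Choose $r=r_k(x\cG(j))$ monomials which are linearly independent on $x\cG(j)$, and let $\mathcal Q\cong\Zz^r$ be their span. Let $\mathcal Q_T\subset\mathcal Q$ consist of the forms vanishing to order at least $T$ on $y\cG$. As $y\cG$ is Galois stable, the subspace in Lemma \ref{jets} is defined over $K$. Hence $\mathcal Q/\mathcal Q_T$ is free of rank $\varrho\le[K:\Qq]\Delta_k(kT)^C$.

Let $Q\in\mathcal Q_T$ and $g\in\cG$. For large $m$, translation by $g$ induces a morphism $X_m\to X_k$. The pull-back of $Q$ is a section $\phi$ as in Lemma \ref{propagate}, with $\kappa=2dc_0k^3$. It vanishes to order at least $T$ at $y$. The infinitesimal neighbourhoods of the section $y\in X_m(\cO)$ are flat over $\cO$, so $\ord_{y_w}\phi\ge T$. Therefore $\ord_{x_w}\phi\ge cT-\kappa$. Given an integer $a\ge1$, take $T=C(a+k^3)$ with $C$ a large integer. We obtain
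$$|Q(xg)|_w\le|p^a|_w\qquad\text{for all }g\in\cG\text{ and }Q\in\mathcal Q_T+p^a\mathcal Q.$$

Suppose $2^r>p^{a\varrho}$. By the pigeonhole principle, $\mathcal Q_T+p^a\mathcal Q$ contains a non-zero $Q$ with coefficients in $\{0,\pm1\}$. Take $a=Cjk^3$ with $C$ a large integer. As $x\cG(j)$ is Galois stable, Lemma \ref{liouville}(b) shows that $Q$ vanishes on it. This contradicts the choice of the monomials. Hence $r\le a\varrho\log_2p\le\Delta_k(jk)^C$.
\end{proof}

\begin{coro}\label{cover}
Let $\Omega\subset\fH$ be compact. For large $k$ and all $j\ge2$, the set
$$\{u\in U:[\tau,u]\in x\cG(j)\text{ for some }\tau\in\Omega\}$$
meets at most $(jk)^C$ cosets $uU_HU(k)$.
\end{coro}

\begin{proof}
Cover $\Omega$ by finitely many neighbourhoods as in Lemma \ref{separate}. If $[\tau,u]$ lies in $x\cG(j)$, then so does $[\tau,uu']$ for all $u'\in U_H$. Each coset that is met thus supplies $\Delta_k$ residue classes modulo $\ell^k$. Now combine Lemma \ref{separate} with Proposition \ref{rank}.
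\end{proof}

The variety $B$ is needed once more, in the next lemma. After that, \emph{rational} always refers to $V=V(A)$. Put $\fn=\Lie N_\Ql$.

\begin{lemm}\label{commutant}
There is a $\Qq$-subalgebra $\fm\subset\End(V)$ with the following properties.
\begin{enumerate}
\item[(a)] The unit group of $\fm_\ell$ contains $H_\Ql$ and $\MT(A)_\Ql$, and the centre of $H_\Ql$ commutes with $\fm_\ell$.
\item[(b)] The normalizer $\mathfrak q$ of $\fn$ in the Lie algebra $\fm_\ell$ satisfies $[\mathfrak q,\mathfrak q]=\fn$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $R\subset\End(V(B))$ be the commutant of $H$. Since $H\supset\MT(B)$, we have $R\subset\End^0(B)$, and $f$ embeds this algebra in $\End^0(A_w)$. Since $H_\Ql\supset G_\ell(A)$, Theorem \ref{known}(b) gives $R\subset\End^0(A)_\ell$. As $\End^0(A_w)_\ell$ acts faithfully on $V_\ell$, it follows that $R\subset\End^0(A)$. Let $\fm$ be the commutant of $R$ in $\End(V)$. Then (a) holds.

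All derivations of $\fn$ are inner, so $\mathfrak q=\fn\oplus\mathfrak z$, where $\mathfrak z$ is the centralizer of $\fn$ in $\fm_\ell$. By (a), $\mathfrak z$ commutes with $H_\Ql$. It therefore lies in $R_\ell$ and is central in $\fm_\ell$. This gives (b).
\end{proof}

\begin{prop}\label{rational}
The subspace $\fn\subset\End(V)_\ell$ is rational.
\end{prop}

\begin{proof}
We may assume $\fn\ne0$. Let
$$W=\textstyle\bigwedge^{\dim N}\fm\subset\bigwedge^{\dim N}\End(V),$$
with $\GL_V$ acting on the larger space by conjugation. The centre of $H_\Ql$ acts trivially on $W_\ell$. Write $W_\ell=E\oplus E'$, where $E$ is the space of $H$-invariants and $E'$ is the sum of the non-trivial constituents. It suffices to show that $E$ is rational. Indeed, the annihilator of $E$ in the Lie algebra $\fm_\ell$ is then rational. It contains $\fn$, and it lies in $\mathfrak q$ because $E\supset\bigwedge^{\dim N}\fn$. So its derived algebra is $\fn$.

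{\bf Step 1: rational matrices close to $H$.} Let $\mu$ be the measure which Lemma \ref{expand} attaches to $E'$. Let $j$ be large, and put $\mu_j=\mu^{*j}$ and $k=j^2$. The measure $\mu_j$ is supported on $\cG(Cj)$ and is invariant under left translation by $\rho_A(\Gal(K))$. By \eqref{galois} and Theorem \ref{tight}, the set of $g$ with $xg\in[\Omega,U]$ has $\mu_j$-measure at least $\eta$. Each such $g$ can be written as $g=\gamma u$ with $\gamma\in\Gamma$, $u\in U$ and $\gamma^{-1}\tau_0\in\Omega$. In particular $\gamma$ lies in a fixed compact subset of $\Sp_{2d}(\Rr)$.

By Corollary \ref{cover}, the elements $u$ which arise from the support of $\mu_j$ lie in at most $j^C$ cosets of $U_HU(k)$. Hence there are distinct cosets $g_1U_H,\dots,g_mU_H$ in that support, of total measure at least $j^{-C}$, with representatives
$$g_i=\gamma_iu_i,\qquad u_i\equiv u_1\pmod{\ell^k}.$$
Since $\|\gamma_i\|=\|g_i\|\le\ell^{Cj}$, we have
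\begin{equation}\label{close}
\|g_ig_{i'}^{-1}-\gamma_i\gamma_{i'}^{-1}\|\le\ell^{-j^2+Cj}\qquad\text{for all } i,i'.
\end{equation}

If $U_Hg_i=U_Hg_{i'}$, then \eqref{close} shows that $\gamma_i\gamma_{i'}^{-1}$ is an integer matrix. Its real size is bounded, so it lies in a fixed finite set. Moreover $\gamma_i$ determines $g_iU_H=\gamma_iU\cap\cG$. Thus each coset $U_Hg$ contains at most $C$ of the $g_i$. By bi-invariance and unimodularity, $\mu_j(U_Hg)=\mu_j(gU_H)$. Using also the symmetry of $\mu_j$, we get
\begin{equation}\label{mass}
\mu_j\Big(\bigcup_iU_Hg_i\Big)\ge j^{-C},\qquad\mu_j\Big(\bigcup_iU_Hg_i^{-1}\Big)\ge j^{-C}.
\end{equation}

{\bf Step 2: their fixed space is small.} Let $W_j\subset W$ be the rational subspace fixed by all $\gamma_i\gamma_1^{-1}$. Suppose that $0\ne t\in(W_j)_\ell\cap E'$, and put $t'=g_1^{-1}t\in E'$. Then $g_i^{-1}t=u_i^{-1}\gamma_1^{-1}t$ has norm $\|t'\|$. By \eqref{close}, the vector $g_it'=g_ig_1^{-1}t$ has norm $\|t\|$.

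If $\|t'\|\le\|t\|$, then $\|gt\|\le\|t\|$ for all $g\in\bigcup U_Hg_i^{-1}$. Otherwise $\|gt'\|\le\|t'\|$ for all $g\in\bigcup U_Hg_i$. For large $j$, either case contradicts Lemma \ref{expand} and \eqref{mass}. Hence $\dim W_j\le\dim E$.

{\bf Step 3: passage to the limit.} Fix a basis of $W$. After clearing denominators in the equations $(\gamma_i\gamma_1^{-1}-1)t=0$, select a maximal independent set of them. This presents $W_j$ as the kernel of an integer matrix $M_j$ with independent rows and entries of real size at most $\ell^{Cj}$. Since $g_ig_1^{-1}$ fixes $E$ pointwise, \eqref{close} gives
$$\|M_jt\|\le\ell^{-j^2+Cj}\|t\|\qquad(t\in E).$$
A non-zero maximal minor of $M_j$ has $\ell$-adic absolute value at least $\ell^{-Cj}$. By Cramer's rule, every unit vector of $E$ is within $\ell^{-j^2+Cj}$ of $(W_j)_\ell$. With Step 2 this gives $\dim W_j=\dim E$, and the Pl\"ucker points of $W_j$ and $E$ are at distance at most $\ell^{-j^2+Cj}$.

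The Pl\"ucker points of $W_j$ and $W_{j+1}$ have coprime integer coordinates of size at most $\ell^{Cj}$. If they were distinct, their distance would be at least $\ell^{-Cj}$. So the sequence $W_j$ is eventually constant, and its limit $E$ is rational.
\end{proof}

{\em From now on $N$ denotes the connected $\Qq$-subgroup of $\Sp_V$ given by Proposition \ref{rational}, and $\Lambda=\Gamma\cap N(\Rr)^+$.} We can now bound the rank on the whole orbit, by extrapolation at the archimedean place.

\begin{prop}\label{whole}
For large $k$ we have $r_k(x\cG)\le\Delta_k\ell^{C\sqrt k}$.
\end{prop}

\begin{proof}
Let $\Omega$ be as in Theorem \ref{tight}. Let $g\in\cG$ satisfy $xg\in[\Omega,U]$, and write $g=\gamma u$ as in the previous proof. The semisimple group $N$ is the stabilizer of a rational vector $\xi$ in a representation of $\GL_V$. The vector $\gamma^{-1}\xi=ug^{-1}\xi\in U\xi$ lies in a fixed $\Zz[1/\ell]$-lattice, and it is bounded at $\ell$ and at infinity. So it lies in a finite set, and $\gamma$ lies in one of finitely many cosets $\Lambda\beta_a$ with $\beta_a\in\Gamma$. Consequently
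\begin{equation}\label{decomp}
g=\lambda g_0,\qquad\lambda\in\Lambda\cap\Omega_N,\quad g_0\in\mathcal C:=\cG\cap\textstyle\bigcup_a\beta_aU,
\end{equation}
where $\Omega_N\subset N(\Rr)^+$ is a fixed compact set.

Let $Q$ be a $k$-form with integer coefficients bounded by $e^{k^4}$, and let $j\ge\sqrt k$. We claim that, for large $k$, if $Q$ vanishes on $x\cG(j)$, then it vanishes on $x\cG(j+1)$.

Fix $g_0=\beta_au\in\mathcal C$. For $\nu\in N(\Rr)^+$ we evaluate $Q$ at
$$[\nu^{-1}\tau_0,g_0]=[\beta_a^{-1}\nu^{-1}\tau_0,u].$$
For $\nu\in\Lambda$ this point is $x\nu g_0$. The blocks of variables are the points $\theta(\beta_a^{-1}\nu^{-1}\tau_0,z)$ for certain $z\in(\Rr/\Zz)^{2d}$ which do not depend on $\nu$. They are holomorphic in $\nu$ on a neighbourhood of $\Omega_N$ in $N(\Cc)$. By compactness we can cover $\Omega_N$ by finitely many coordinate cubes $I$, with polydiscs $\mathbb D\subset N(\Cc)$ as in Lemma \ref{schwarz}, that have the following property. For every $z$ and $a$, one homogeneous coordinate has at least half the maximal modulus throughout $\mathbb D$. Dividing by these coordinates turns $Q$ into a holomorphic function on $\mathbb D$, bounded by $e^{Ck^4}$. This function vanishes at all $\lambda\in\Lambda\cap I$ with $\|\lambda\|\le\ell^{j-C}$. Lemma \ref{schwarz} gives, for some $\alpha>0$,
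$$|Q(x\lambda g_0)|_\infty\le\exp(Ck^4-e^{j^\alpha})\qquad(\lambda\in\Lambda\cap\Omega_N,\ g_0\in\mathcal C).$$
By Theorem \ref{tight} and \eqref{decomp}, this bound applies to a proportion at least $\eta$ of the conjugates of any point of $x\cG(j+1)$. Since $k\le j^2$, the claim follows from Lemma \ref{liouville}(b).

Put $j_0=\lceil\sqrt k\rceil$. The image of $x\cG(j_0)$ in $X_k$, together with its conjugates over $\Qq$, has $m\le[K:\Qq]\Delta_k\ell^{Cj_0}$ points. Choose $r=r_k(x\cG)$ monomials which are linearly independent on $x\cG$, and suppose $r\ge2m$. Vanishing at these $m$ points is a system of linear equations whose solution space is defined over $\Qq$. By Lemma \ref{liouville}(a), each equation has logarithmic height at most $Cj_0k^3$. As $\log r\le Ck^3$, the solution space has logarithmic height at most $Cmj_0k^3$, and its dimension is at least $m$. Siegel's lemma \cite{BV} gives a non-zero integer solution $Q$ with coefficients at most $e^{Cj_0k^3}\le e^{k^4}$. By the claim and induction, $Q$ vanishes on $x\cG$. This contradiction shows that $r<2m$.
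\end{proof}

\begin{prop}\label{hodge}
The group $\MT(A)$ normalizes $N$.
\end{prop}

\begin{proof}
Let $Y_k\subset X_{k,\Cc}$ be the Zariski closure of $\{[\nu\tau_0,1]:\nu\in N(\Rr)^+\}$. It is irreducible, because $N(\Rr)^+$ is a connected real analytic manifold. It maps onto $Y_0$, so it is an irreducible component of the preimage of $Y_0$. For $\lambda\in\Lambda$ we have $[\lambda\tau_0,1]=x\lambda^{-1}$. By Lemma \ref{schwarz}(a), the set $Y_kU_H$ lies in the Zariski closure of $x\cG$.

Choose $\tau\in N(\Rr)^+\tau_0$ above a point of the smooth locus $Y$ of $Y_0$. Let $\Pi\subset\Gamma\cap U$ be the monodromy group of $Y$ at that point. Over $Y$, the variety $Y_k$ is the connected component through $[\tau,1]$ of an \'etale cover. So $Y_kU_H$ contains $[\tau,u]$ for all $u\in\Pi U_H$. By Lemma \ref{separate} and Proposition \ref{whole}, the group $\Pi$ meets at most $\ell^{C\sqrt k}$ cosets $uU_HU(k)$. The same is true of its closure $\ol\Pi$ in $U$.

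Suppose that $\xi\in\Lie\ol\Pi$ does not lie in $\Lie H_\Ql$. For small $s\in\Zz_\ell$, the relation $\exp(s\xi)\in U_HU(k)$ forces $|s|_\ell\le C\ell^{-k}$. Then $\ol\Pi$ meets at least $c\ell^k$ cosets, which is impossible for large $k$. Hence a subgroup of finite index in $\Pi$ lies in $H(\Ql)$. The connected algebraic monodromy group $P$ of $Y$ is semisimple by Theorem \ref{fixed}, so $P\subset N$.

By the same theorem, $\nu\tau\in P(\Rr)^+\tau$ for all $\nu\in N(\Rr)$ near $1$. Let $\mathfrak k$ be the Lie algebra of the stabilizer of $\tau$ in $N(\Rr)$. Comparing the dimensions of the two orbits, we get
$$\Lie N_\Rr=\Lie P_\Rr+\mathfrak k.$$
The Hodge structure $h_\tau$ normalizes $P$ and centralizes $\mathfrak k$. So it normalizes $N$, and so does its $N(\Rr)$-conjugate $h_{\tau_0}$. The normalizer of $N$ is a $\Qq$-group, so it contains $\MT(A)$.
\end{proof}

\begin{thm}\label{main}
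Let $A$ and $B$ be abelian varieties over $\Qb$ with good reduction at $w\nmid2\ell$, and fix a $w$-congruence. Let $H\subset\GL_{V(B)}$ be an algebraic $\Qq$-subgroup containing $\MT(B)$. If $G_\ell(A)\subset H_\Ql$, then $\MT(A)_\Ql\subset H_\Ql$.
\end{thm}

\begin{proof}
Make the reductions of Lemma \ref{normalize}. By Proposition \ref{hodge} and Lemma \ref{commutant}(a), the Lie algebra of $\MT(A)_\Ql$ lies in $\mathfrak q$. By Lemma \ref{commutant}(b), the derived group of $\MT(A)_\Ql$ lies in $N_\Ql\subset H_\Ql$. By Theorem \ref{known}(c), its connected centre lies in $G_\ell(A)\subset H_\Ql$. These two subgroups generate $\MT(A)_\Ql$.
\end{proof}

\begin{coro}\label{transfer}
If a $w$-congruence, with $w\nmid2\ell$, identifies $G_\ell(A)$ with $G_\ell(B)$, then it identifies $\MT(A)_\Ql$ with $\MT(B)_\Ql$.
\end{coro}

\begin{proof}
By Theorem \ref{known}(a), Theorem \ref{main} applies with $H=\MT(B)$. Then exchange $A$ and $B$.
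\end{proof}

\section{Specialization to a finite field}

Let $A/\Qb$ have good reduction at a place $w$ of residue characteristic $p\ne\ell$. Inside $H^{2i}(A,\Ql(i))=H^{2i}(A_w,\Ql(i))$ we have the $\Qq$-space $\cH^i(A)$ of Hodge classes, the $\Ql$-space $\cT^i(A)$ of Tate classes, that is, of invariants of $G_\ell(A)$, and the $\Qq$-space $\cZ^i(A_w)$ of algebraic classes.

\begin{thm}[\cite{OAI2}, using \cite{OAI1}]\label{oai}
We have $\cH^i(A)\subset\cZ^i(A_w)$ for all $i$.
\end{thm}

\begin{lemm}\label{pairing}
We have $\cZ^i(A_w)\cap\cH^i(A)_\ell=\cH^i(A)$.
\end{lemm}

\begin{proof}
Cup product is a perfect pairing $\cH^i(A)\times\cH^{\dim A-i}(A)\to\Qq$. By Theorem \ref{oai}, an algebraic class on $A_w$ has rational cup product with every element of $\cH^{\dim A-i}(A)$.
\end{proof}

Let $A_0$ be an abelian variety over $\ol{\Ff}_p$. Let $\Fr$ be the Frobenius of a model over $\Ff_q$, where the field is so large that $Z=\Qq[\Fr]$ is the centre of $\End^0(A_0)$ and the Zariski closure $\Tt\subset Z^\times$ of $\Fr^\Zz$ is a torus. Cocharacters of $Z^\times$ are integer valued functions on $\Hom(Z,\Qb)$. Such a function $\varphi$ is a cocharacter of $\Tt$ if and only if $\sum n_s\varphi(s)=0$ whenever $\prod s(\Fr)^{n_s}=1$. The \emph{slope function} is ${\rm sl}(s)=w(s(\Fr))/w(q)$, where $w$ is written additively.

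\begin{defi}\label{CC}
A {\bf CM type of $\Tt$} is a cocharacter $\varphi$ of $\Tt$ with values in $\{0,1\}$ such that $\varphi(s)+\varphi(\ol s)=1$ for all $s$. We say that $A_0$ satisfies {\bf CC} if ${\rm sl}$ lies in the convex hull of the CM types of $\Tt$.
\end{defi}

The set of CM types of $\Tt$ is Galois stable, so the condition does not depend on $w$. It is the same for $A_0$ and for all its powers.

\begin{rema}\label{dense}
\begin{enumerate}
\item[(a)] If $A_0$ is ordinary, then ${\rm sl}$ is itself a CM type of $\Tt$, so CC holds.
\item[(b)] Let $A$ be defined over a number field $K$ over which its algebraic monodromy groups are connected. Then CC holds at a set of places of $K$ of density one. Indeed, by Serre's results the rank of these groups is independent of the prime, and it equals $\dim\Tt$ at a set of places of density one. At such a place above $p$, the torus $\Tt$ is maximal in the crystalline form of $G_p(A)$. By Mazur's inequality for this group, ${\rm sl}$ lies in the convex hull of those cocharacters of $\Tt$ which are conjugate to a Galois conjugate of the Hodge cocharacter. These are CM types of $\Tt$. For both facts see \cite[Thm. 2.3 and \S3]{Pink}.
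\end{enumerate}
\end{rema}

The following construction adapts Honda's use of the Shimura--Taniyama formula \cite{Tate71}.

\begin{lemm}\label{lift}
Assume that $A_0=A_w$ satisfies CC. There are a totally real field $F$, an abelian variety $B/\Qb$ with $Z\otimes F\subset\End^0(B)$, and a $Z\otimes F$-linear $w$-congruence from $A\otimes\cO_F$ to $B$, such that $\MT(B)\subset\Res_{F/\Qq}\Tt_F$.
\end{lemm}

\begin{proof}
Since a CM type exists, $Z$ is a product of CM fields $Z_a$. Embed $\Qb$ in $\ol{\Qq}_p$ by $w$. The function ${\rm sl}$ is rational, so it is a rational convex combination of CM types. Choose a finite Galois extension $L/\Qq_p$ which contains all $s(Z)$ and has sufficiently divisible degree. With $D=\Gal(L/\Qq_p)$ we can then write
$${\rm sl}=\frac1{|D|}\sum_{\delta\in D}\varphi_\delta,$$
where the $\varphi_\delta$ are CM types of $\Tt$. Choose a totally real field $F$ with an embedding $\iota:F\to L$ inducing $F\otimes\Qq_p\cong L$. The embeddings of $F$ are the $\delta\iota$. Define a function on $\Hom(Z\otimes F,\Qb)$ by
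$$\Phi(\delta s,\delta\iota)=\varphi_\delta(s).$$
It is a CM type of the algebra $Z\otimes F$ and a cocharacter of $\Res_{F/\Qq}\Tt_F$. Let $B_a$ have complex multiplication by $Z_a\otimes F$ of type $\Phi$. Put $B=\prod B_a^{n_a}$, where $n_a$ is the rank of the $Z_a$-part of $V_\ell(A)$ over $(Z_a)_\ell$. Then $\MT(B)\subset\Res_{F/\Qq}\Tt_F$.

After enlarging $q$, let $\Fr'\in Z\otimes F$ be the $q$-Frobenius of $B_w$. By the Shimura--Taniyama formula, its slope at $(s,\iota)$ is the mean of $\Phi$ over the $D$-orbit of $(s,\iota)$. This mean is ${\rm sl}(s)$. So $\Fr'/\Fr$ has absolute value one at every place, and after enlarging $q$ again we have $\Fr'=\Fr$. The $(Z\otimes F)_\ell$-modules $V_\ell(A)\otimes F$ and $V_\ell(B)$ are isomorphic. By Tate's theorem \cite{Tate66} there is a $Z\otimes F$-linear quasi-isogeny $f:(A\otimes\cO_F)_w\to B_w$.

Polarize $A\otimes\cO_F$ by a polarization of $A$ and the trace form. Choose a polarization $\lambda$ of $B$ whose Rosati involution is complex conjugation on $Z\otimes F$. The polarization transported by $f$ induces the same involution on $Z\otimes F$. It therefore equals $\lambda_w\circ\alpha$ for a $Z\otimes F$-linear $\alpha\in\End^0(B_w)$. The $Z\otimes F$-linear endomorphisms of $B$ form the algebra $\prod M_{n_a}(Z_a\otimes F)$, which already spans the commutant of $Z\otimes F$ in $\End(V_\ell(B))$. Hence $\alpha$ lifts to $B$. A multiple of $\lambda\circ\alpha$ is a polarization, since this is true on the special fibre. So $f$ is a $w$-congruence.
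\end{proof}

\begin{thm}\label{cycles}
Let $A/\Qb$ have good reduction at $w\nmid2\ell$, and assume that $A_w$ satisfies CC. Then
$$\cH^i(A)=\cT^i(A)\cap\cZ^i(A_w)\qquad\text{for all } i.$$
\end{thm}

\begin{proof}
The inclusion $\subset$ follows from Theorems \ref{known}(a) and \ref{oai}. Let $t$ lie in the right hand side, and view it as an alternating $2i$-linear form on $V_\ell(A)$ with values in $\Ql(i)$. Take $F$ and $B$ from Lemma \ref{lift} and put $A'=A\otimes\cO_F$. Let $t_F$ be the $F$-multilinear extension of $t$ to $V_\ell(A')$, and let $t'=\Tr_{F/\Qq}\circ t_F$.

The symmetric form $\Tr_{F/\Qq}(b_1\cdots b_{2i})$ is a rational combination of $2i$-th powers of linear forms $\psi:\cO_F\to\Zz$. So $t'$ is a rational combination of the pull-backs of $t$ along the homomorphisms $1\otimes\psi:A'\to A$. Hence $t'\in\cT^i(A')$, and $t'$ is algebraic on $A'_w$ and therefore on $B_w$.

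As $t$ is algebraic on $A_w$, it is fixed by a power of Frobenius, hence by $\Tt$. Therefore $t'$ is fixed by $\Res_{F/\Qq}\Tt_F\cap\GSp_{V(B)}$, which contains $\MT(B)$. By Lemma \ref{pairing} for $B$, we get $t'\in\cH^i(B)$.

The stabilizer $H$ of $t'$ in $\GSp_{V(B)}$ is thus a $\Qq$-group. It contains $\MT(B)$, and $H_\Ql$ contains $G_\ell(A')$. By Theorem \ref{main}, the group $\MT(A')_\Ql$ fixes $t'$, that is, $t'\in\cH^i(A')_\ell$. The pull-back of $t'$ along $A\to A'$, $a\mapsto a\otimes1$, is $[F:\Qq]\,t$. So $t\in\cH^i(A)_\ell$, and Lemma \ref{pairing} for $A$ finishes the proof.
\end{proof}

\begin{coro}\label{MTcrit}
Let $A$ and $w$ be as in Theorem \ref{cycles}. The following are equivalent:
\begin{enumerate}
\item[(a)] $G_\ell(A)=\MT(A)_\Ql$.
\item[(b)] For all $n$ and $i$, the space $\cT^i(A^n)$ is spanned over $\Ql$ by elements of $\cZ^i(A_w^n)$.
\end{enumerate}
\end{coro}

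\begin{proof}
By Theorem \ref{cycles} for $A^n$, condition (b) says that $\cT^i(A^n)=\cH^i(A^n)_\ell$ for all $n$ and $i$. By Theorem \ref{known}, both groups in (a) are reductive and contain the homotheties. So each is determined by its invariants in the spaces $\End(V_\ell(A))^{\otimes m}$. These spaces are direct summands of $H^{2m}(A^{2m},\Ql(m))$.
\end{proof}

\begin{thm}\label{schemes}
Let $S$ be a normal connected scheme, flat and of finite type over $\Zz[1/2\ell]$. Let $\pi:\AAA\to S$ be an abelian scheme and let $t\in H^0(S,R^{2i}\pi_*\Ql(i))$. Then conditions (a), (b) and (c) of Theorem \ref{thmA} are equivalent.
\end{thm}

\begin{proof}
By flatness, every closed point $s$ is the specialization, at some place $w$, of a point $\tilde s\in S(\Qb)$. So (a)$\Rightarrow$(b) follows from Theorem \ref{oai}. Remark \ref{dense}(b), applied to the fibre at any point of $S(\Qb)$, shows that some closed fibre satisfies CC. This gives (b)$\Rightarrow$(c).

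Assume (c) and choose $\tilde s$ as above. The class $t_{\tilde s}$ is a Tate class because $t$ is a global section. By Theorem \ref{cycles} it is a Hodge class. The same argument applies to every $\Gal(\Qq)$-conjugate of $\tilde s$, with the conjugate place. Since $S_\Qq$ is irreducible, these conjugates meet every connected component of $S(\Cc)$. On each component, $t$ is a flat section which is rational at one point, hence everywhere. It is of type $(0,0)$ at one point, hence everywhere, by the theorem of the fixed part \cite[4.1]{Del71} applied to a resolution of the component. This proves (a).
\end{proof}

\begin{rema}
If the Hodge conjecture holds for the complex fibres of $\AAA$, then Theorem \ref{schemes} shows that a monodromy invariant class which is algebraic on one closed fibre satisfying CC is algebraic on every geometric fibre. Condition CC enters only through Lemma \ref{lift}. Theorem \ref{main} applies at any good place prime to $2\ell$ where the class becomes a Hodge class on some congruent abelian variety. We do not know whether CC can be removed from Theorem \ref{cycles}; the Mumford--Tate conjecture predicts that it can.
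\end{rema}

\end{document}
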